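# Sorting with priced comparisons has competitive ratio $\tilde\Theta(\sqrt n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charikar et al. asked how well one can sort when every comparison has its own price and the cost is measured against the cheapest proof of the order. For arbitrary prices, the best known bounds on the competitive ratio were $\Omega(\log n)$ and $O(n)$. We show that the optimal randomized ratio is $\sqrt n$, up to polylogarithmic factors.

## 1. Introduction

A set of $n$ vertices has a hidden order $v_1\prec\dots\prec v_n$. Each pair has a known price $c(u,v)\in[0,\infty]$, which is paid to compare it. Every proof of the order must compare all consecutive pairs, so the cheapest proof costs
$$\mathrm{OPT}=\sum_{k<n}c(v_k,v_{k+1}).$$
We assume this is finite. An algorithm is *$\rho$-competitive* if its expected cost is at most $\rho\cdot\mathrm{OPT}$ for all prices and orders. The problem was posed by Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai [1].

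**Previous results.** Prices in $\{1,\infty\}$ give *generalized sorting*. Huang, Kannan and Khanna [2] solved it with $\tilde O(n^{3/2})$ comparisons. Lu, Ren, Sun and Zhang [3] showed that $O(n\log n+w)$ comparisons suffice, given predicted answers with $w$ mistakes. Their theorem underlies the later improvements [4, 5, 6, 7] and the optimal $O(n\log n)$ bound of Daliri and Mackey [8]. The ratio for these prices is therefore $\Theta(\log n)$.

Polylogarithmic ratios are also known for several structured price functions [9, 10]. Without such structure, the known ratios were:

- $\tilde O(n^{3/4})$ for prices in $\{0,1,n,\infty\}$, by Goswami and Jacob [11];
- $\tilde O(n^{1-1/(2W)})$ for $W$ distinct prices, by Jiang, Wang, Zhang and Zhang [12];
- $O(n)$ for arbitrary prices, by Gupta and Kumar [9] (see [12]).

An $\Omega(n)$ bound for finding the maximum has sometimes been quoted for sorting, but it does not apply [11, 12]. I know of no earlier lower bound above $\Omega(\log n)$.

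**New results.**

**Theorem 1.** There is an always correct randomized algorithm for arbitrary prices that is $O(\sqrt n\log^5 n)$-competitive and runs in expected polynomial time.

**Theorem 2.** Every randomized algorithm has competitive ratio $\Omega(\sqrt n/\log^9 n)$. This holds even with unlimited computation, error probability $1/3$, and $O(\log n)$ distinct prices.

The algorithm adapts the random incomparable-pair certificates of [3]. Lemma 5 adapts the landmark technique of [8], which is credited there to Mumey [7]. Lemma 9 follows the proof of the lopsided local lemma [13]. All proofs are self-contained, and $n$ is assumed large.

## 2. The algorithm

### 2.1 Setup

We give a procedure that receives $T>0$. If $T\ge\mathrm{OPT}$, it finds and certifies the order with probability at least $0.9$, at expected cost $O(T\sqrt n\log^5n)$.

This implies Theorem 1. Abort the procedure before it spends ten times that bound, so that it still succeeds with probability at least $0.8$. First make all free comparisons. If they do not determine the order, start with $T$ equal to the least positive price and double $T$ after each failure. The expected sum of the guesses is $O(\mathrm{OPT})$.

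Add a dummy minimum $v_0$, with free comparisons. Let $J=\lceil\log_2n\rceil$. For $0\le\ell\le J$, let $E_\ell$ be the pairs of price at most $2^\ell T/n$. Let $\ell(u)$ be the least level containing the pair formed by $u$ and its true predecessor. Then
$$\sum_u2^{\ell(u)}\le3n.\tag{1}$$

The procedure keeps a set $Q$ of *recorded* true arcs, initially those leaving $v_0$. Write $\le_Q$ for reachability in $Q$. A vertex is *unfinished* if the arc from its true predecessor is not recorded.

A vertex $u$ may be *asleep* on a set $Z_u$ of vertices found to be smaller than $u$. It can wake when $Z_u$ is a chain under $\le_Q$. Only on waking are the arcs from $Z_u$ to $u$ recorded. After each round we repeatedly wake the least-indexed vertex that can wake. The sets $Z_u$ are used in no other way.

Let $F$ consist of the vertices $u$ for which $\{t:t\le_Qu\}$ is a chain of awake vertices. Under $\le_Q$, this is a tree rooted at $v_0$. A *head* is a vertex of $F$ that has a sibling.

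**Lemma 3.** At least half of the heads are unfinished. The first unfinished vertex $u^*$ is a head, and the vertices before it form the path in $F$ from $v_0$ to its true predecessor $t^*$.

*Proof.* The parent of a finished vertex is its true predecessor, so each vertex has at most one finished child.

The vertices before $u^*$ form a chain under $\le_Q$. Hence they and $u^*$ are awake and lie in $F$. The parent of $u^*$ is on this chain and is not $t^*$, so $u^*$ has a sibling. ∎

The procedure stops when $Q$ determines the order, or after $100n$ rounds. Each round draws a level $\ell$ with probability proportional to $2^{-\ell}$ and compares only pairs in $E_\ell$. Put $L=\lceil\sqrt n\log^{3/2}n\rceil$. A round is *narrow* if there are at most $L$ heads, and *wide* otherwise.

### 2.2 Narrow rounds

**Lemma 4.** Using $O(L\log^2n)$ comparisons, a narrow round records $(t^*,u^*)$ whenever this pair is in $E_\ell$.

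*Proof.* Keep $F$ fixed during the round. It has at most $L$ leaves. Its heavy-path decomposition therefore has at most $L$ paths, and each path from the root meets $O(\log n)$ of them.

A *candidate* is a pair $(t,u)\in E_\ell$ in which $u$ is a head and $t$ lies in the subtree of a sibling of $u$. While candidates remain, choose a heavy path $H$ containing the first entry of one. Among those candidates, take $(t,u)$ with $t$ nearest the root. Binary search among the remaining candidates $(t',u)$ with $t'\in H$ for the last $t'\prec u$.

- If there is none, delete all candidates with first entry in $H$. Each such first entry is larger than $u$, but its root path does not contain $u$. So it is not $t^*$.
- Otherwise record $(t',u)$. Delete all candidates $(t'',u)$ except those where $t''$ is a descendant of $t'$ outside $H$. If $u=u^*$, then $t'$ is on the root path of $t^*$. So $(t^*,u^*)$ is deleted only if it has just been recorded.

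The first case occurs at most once per heavy path. The second occurs $O(\log n)$ times per head. ∎

### 2.3 Wide rounds

The next lemma lets most heads sample their smaller neighbors, however rare those neighbors are.

**Lemma 5.** Suppose each $u$ in a set $B$ has a list $N(u)$ of other vertices. Let $U(u)=\{t\in N(u):t\prec u\}$ and $1/n\le\delta\le1$. With $O(\delta^{-1}n\log^3n)$ comparisons between vertices and their list entries, one can compute at most $J$ sublists of each $N(u)$ with the following property.

Call $u$ *served* if some sublist contains $U(u)$ and has size at most $4|U(u)|$. The expected number of unserved $u$ with $U(u)\ne\emptyset$ is at most $\delta|B|$.

*Proof.* For $d=2^J,2^{J-1},\dots,4$, we shrink lists of size at most $d$ to lists of size at most $d/2$. In one stage, let $Y(x)$ be the entries of the current list of $x$ that are larger than $x$.

Any sequence $x_1,\dots,x_k\in B$ of *landmarks* defines new lists, as follows. The index of a vertex $t$ is the least $j$ with $t\in Y(x_j)$, or $\infty$ if there is none. Each list keeps its $d/2$ entries of largest index, with fixed tie-breaking. The sequence *damages* $u$ if the list of $u$ has at most $d/4$ entries smaller than $u$ and loses one of them.

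Sample $q$ members of $B$ independently and uniformly, and compare each with its whole list. Process them in decreasing order of a linear extension of the answers. A vertex is *covered* if it lies in $Y(x_j)$ for a landmark chosen so far. Make $x$ the next landmark if $Y(x)$ has more than $d/4$ uncovered vertices. This chooses at most $4n/d$ landmarks.

No sampled $x$ is damaged. Just after $x$ is processed, at most $d/4$ vertices of $Y(x)$ are uncovered. Every smaller entry $t$ is uncovered, since answers $x_j\prec t\prec x$ would contradict the processing order. Uncovered entries receive larger indices than covered ones. So if there are at most $d/4$ smaller entries, all of them are kept.

Put $\eta=\delta/(2J)$. There are at most $(n+1)^{4n/d}$ landmark sequences. A sequence that damages more than $\eta|B|$ vertices damages no sampled vertex with probability at most $e^{-\eta q}$. Thus some $q=O(\eta^{-1}(n/d)\log n)$ makes the expected number of damaged vertices at most $2\eta|B|$. The stage uses $qd=O(\eta^{-1}n\log n)$ comparisons.

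Finally, suppose $U(u)\neq\emptyset$ and $u$ is never damaged. Then its list contains $U(u)$ when the size bound $d$ first satisfies $d<4|U(u)|$. ∎

Let $N_\ell(u)$ be the $E_\ell$-neighbors $t$ of $u$ with $t\not\le_Qu$. Let $U_\ell(u)$ be those that are smaller than $u$. These sets only shrink.

A wide round applies Lemma 5 to the heads, with lists $N_\ell(u)$ and $\delta=1/(4J+4)$. Each head $u$ is then compared with $\Theta(\log n)$ independent uniform entries of each nonempty sublist. It falls asleep on the set $Z_u$ of entries found to be smaller. The round uses $O(n\log^4n)$ comparisons.

**Lemma 6.** With probability $1-O(n^{-4})$, the following holds throughout. If $u$ is served at level $\ell$, then on its next waking $|U_\ell(u)|$ is at most $7/8$ of its value when served.

*Proof.* Fix one serving, with $U=U_\ell(u)\ne\emptyset$. Fix all randomness except the draws that define $Z_u$. Consider the run in which $u$ never wakes again. It is independent of these draws, agrees with the real run until $u$ wakes, and passes through $O(n^2)$ values of $Q$. Fix one such value, and consider the draws from the sublist that serves $u$.

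Suppose at least half of the pairs in $U\times U$ are incomparable under $\le_Q$. Two draws form such a pair with probability at least $1/32$. So $Z_u$ is a chain with probability at most $n^{-8}$.

Otherwise, at least $|U|^2/4$ pairs satisfy $z'\le_Qz$. Then at least $|U|/8$ vertices $z\in U$ are reachable from at least $|U|/8$ members of $U$. With probability at least $1-n^{-8}$, the set $Z_u$ contains such a $z$. Recording $(z,u)$ gives the claimed decrease.

A union bound over rounds, heads and values of $Q$ finishes the proof. ∎

### 2.4 The cost

Level $\ell$ has probability between $2^{-\ell-1}$ and $2^{-\ell}$.

Give a narrow round the reward $2^{\ell(u^*)}$ if it finishes $u^*$. By Lemma 4, its conditional expected reward is at least $1/2$. By (1), there are at most $6n$ narrow rounds in expectation.

Give a wide round the reward $2^{\ell(u)}$ for each unfinished head $u$ served at level $\ell(u)$. The set $U_{\ell(u)}(u)$ is nonempty, because it contains the true predecessor of $u$. If there are $b>L$ heads, Lemmas 3 and 5 give conditional expected reward at least
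$$\tfrac12\bigl(b/2-(J+1)\delta b\bigr)\ge L/8.$$
In the event of Lemma 6, each vertex earns this reward $O(\log n)$ times. Outside that event the total reward is $O(n^2)$. By (1), there are $O(n\log n/L)$ wide rounds in expectation.

The expected number of rounds is thus at most $7n$, so the procedure succeeds with probability at least $0.9$. The price cap $2^\ell T/n$ of a round has expectation at most $(J+1)T/n$. The expected cost is therefore
$$O\!\left(\frac{T\log n}{n}\Bigl(nL\log^2n+\frac{n\log n}{L}\,n\log^4n\Bigr)\right)=O(T\sqrt n\log^5n).$$
All steps take polynomial time. This proves Theorem 1. ∎

## 3. The hard instance

The order will encode a hidden binary tree with $R$ leaves, where $R$ is roughly $\sqrt n$. Each node has a key that takes about $R$ comparisons to guess. Comparisons belonging to depth $i$ cost $2^{-i}$. Each depth therefore adds little to OPT, but costs about $R$ to uncover.

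Parents create their children's keys using vertices called *jumpers*. The leaves hide the unused jumpers. Intermediaries called *riders* ensure that uncovering a child does not identify its parent.

### 3.1 The secret

Let $r$ be large, let $R=2^r$, and let $C=2^m$ be the least power of two with $C\ge2000r$. The *nodes* of depth $i$, for $0\le i\le r$, are the strings in $\{0,1\}^i$. Nodes of depth $r$ are *leaves*. Juxtaposition denotes concatenation, and a bar denotes bitwise complement.

The *secret* consists of the following independent uniform choices.

1. **Tree.** For each $i\ge1$, choose a bijection from the nodes of depth $i$ to the pairs $(x,b)$, where $x$ has depth $i-1$ and $b\in\{0,1\}$. The node sent to $(x,b)$ is child $b$ of $x$.

2. **Addresses.** For each $i$, choose a bijection $u\mapsto a_u$ from the nodes of depth $i$ to $\{0,1\}^i$, subject to the following condition. For $0\le s<i$, let $\tau_s(u)$ be the last $\min(i,i-s+m)$ bits of $a_u$, followed by the first $s$ bits of $u$. Each map $\tau_s$ must be injective. Lemma 9 shows that such bijections exist.

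3. **Pools.** A pool of depth $i$ has $R$ *cells* $(y,j)\in\{0,1\}^i\times\{0,1\}^{r-i}$. The cells with the same $y$ form a *block*. Choose one *selected* cell in each block, and a bijection between the other cells and the first $R-2^i$ leaves. Each depth has a *key pool*, with selected cells $(u,j_u)$. Each positive depth also has an *address pool*, with selected cells $(a,\phi_a)$.

4. **Pads.** Each node $x$ has a string $p_x\in\{0,1\}^r$.

The *key* of $u$ is the $r$-bit string $\kappa_u=j_ua_u$.

Each node also has *targets*. The targets of a leaf are the cells matched to it. For each child $u$ of a node $x$, put $a=a_u$ and $\phi=\phi_a$. Then $x$ has the targets
$$a\phi,\qquad u\phi,\qquad\tau_s(u)\phi,\qquad\tau_s(u)u_{s+1}\phi\qquad(0\le s<|u|).\tag{2}$$
Every node has $O(r)$ targets, each of length between $r$ and $r+m+1$.

### 3.2 Wires and gates

For each secret we describe a walk that visits every vertex once. This walk is the hidden order. Some of its steps are called *links*, and we price them in §3.3. All other steps are free. A pair that is not a step for any secret has infinite price.

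A *wire* is a sequence of vertices $v^-,v^+$, where $v$ runs lexicographically through all strings of some fixed length. To *write* the value $v$, walk from the start of the wire to $v^-$. To *read* the wire later, walk from $v^+$ to its end.

A *gate* consists of *slots*, indexed by strings and executed in lexicographic order. Each slot begins and ends with its own marker vertices.

A *carrier* consists of an already written input wire and a new output wire. Their values have a common prefix, followed in each case by an *offset*. The prefix determines the carrier's slot through a strictly increasing map, which is the identity unless stated otherwise. To *run* the carrier is to read its input and then write its output.

The wires of a gate and their roles are fixed. Only their values, and hence the carriers' slots, depend on the secret. A step from the end of a write to the start of a read is a link. The offsets on its two sides always agree.

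**Switch.** This gate belongs to a node with key $\kappa$. It has slots $0,1$ and carriers $Y_0,Y_1$, one in each slot. If $Y_\iota$ has slot $\tau$ and input offset $w$, then slot $\tau$ does the following:

> Write a new wire $O_\tau$. Run $Y_\iota$ with output offset $\kappa$. Read a spare wire $I_\tau$ that holds $\kappa$.

In a switch of the first kind, $O_\tau$ receives $\iota w$. In one of the second kind, it receives $w$ followed by further bits, which may depend on the secret in any way. In both kinds the offset of $O_\tau$ is $w$, and that of $I_\tau$ is $\kappa$.

Suppose $Y_0,Y_1$ hold $\beta w$ and $\bar\beta\bar w$, where $\beta$ is a bit. A switch of the first kind produces wires holding $0w$ and $1\bar w$, in a secret-dependent order. A switch of the second kind turns these into two fixed wires holding $w\delta$ and $\bar w\bar\delta$, for any desired $\delta$.

In this way a node $x$ can *prepare* a wire holding a target $z$. It starts from $\kappa_x,\bar\kappa_x$ and slides an $r$-bit window $2r$ times along $\kappa_xp_xz$. The last shift appends all remaining bits of $z$. This consumes $O(r)$ wires holding $\kappa_x$ or $\bar\kappa_x$.

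**Transport.** Each slot has its own *clock* wire and at most one *convoy* of three carriers $B,Y,B'$. An empty slot walks through its whole clock. An occupied slot does the following:

> Write the clock. Run $B$, $Y$ and $B'$. Read the clock.

The clock's value and all offsets equal one string $\phi$, except that the output of $Y$ and the input of $B'$ have offset $\delta\phi$. Here $\delta$ is a bit or is empty.

**Birth.** This gate is attached to a pool. It has one new vertex, a *jumper*, for each cell. Its slots are the blocks. Every slot has two convoys, $(B,Y,B')$ and $(D,Z,D')$, with separate clocks and empty $\delta$.

We insert vertices into the input wires, immediately after the values with prefix $\tau$, for every $\tau$. Each $Y$ gets $g_\tau^-,g_\tau^+$. Each $Z$ gets $g_{\tau,j}^-,g_{\tau,j}^+$ for all cells $(\tau,j)$, in order.

If $(\tau,j)$ is selected, slot $\tau$ does the following.

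1. Write the first clock, run $B$, and read $Y$ up to $g_\tau^-$.
2. Write the second clock, run $D$, and read $Z$ up to $g_{\tau,j}^-$.
3. Visit the jumper of $(\tau,j)$.
4. Finish running $Y$ from $g_\tau^+$, run $B'$, and read the first clock.
5. Write a new wire $W_\tau$ with value $j$, possibly followed by further bits.
6. Finish running $Z$ from $g_{\tau,j}^+$, run $D'$, and read the second clock.

Besides the convoy links there are two *special* links. One goes from the jumper to $g_\tau^+$. The other goes from $W_\tau$ to $g_{\tau,j}^+$ and has offset $j$. By ordering the vertices $g_{\tau,j}^\pm$ according to $\bar j$, we can write $\bar j$ instead of $j$.

The carriers' outputs hold the same values as their inputs, so births can be repeated.

### 3.3 The walk

**First part.** The root gets exactly the key wires it will consume. Each comes from a one-slot gate with one new jumper per cell of the root's key pool. The gate writes $\kappa$ or $\bar\kappa$, visits the selected jumper, and takes a link to its end marker.

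Then, for $i=1,\dots,r$, do the following.

- **(a)** The nodes of depth $i-1$ prepare the target wires needed in (b)–(d).
- **(b)** Perform two births with the address pool of depth $i$. In slot $a$, all six carriers hold $a\phi_a$. They are supplied by the parent of the node with address $a$. This creates two wires holding $\phi_a$, the *riders* of $a$.
- **(c)** For $s=0,\dots,i-1$, perform one transport for each of the two families of riders. The rider of $a=a_u$ holds $u_1\cdots u_s\phi_a$ and is the input of $Y$. Its slot is $\tau_s(u)$, which for fixed $a$ is strictly increasing in $u_1\cdots u_s$. The parent of $u$ supplies $B$ and $B'$, holding $\tau_s(u)\phi_a$ and $\tau_s(u)u_{s+1}\phi_a$. The output of $Y$ becomes the new rider of $a$.
- **(d)** Perform $O(r^2)$ births with the key pool of depth $i$. In slot $u$, the inputs of $Y$ and $Z$ are the riders of $a=a_u$, which now hold $u\phi_a$. The parent supplies the other four carriers, with the same value. The new wires receive $\kappa_u$ or $\bar\kappa_u$, as many as $u$ needs.

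Finally, each leaf prepares one *cell wire* for each of its targets.

**Last part.** Make a mirror copy of this construction, with the same secret but with strings ordered using $1<0$. The last part of the walk is the mirror walk, reversed.

Identify every unread wire, other than a cell wire, with the reversal of its mirror twin. This identifies $v^+$ with the twin's $v^-$. The last part then visits exactly the unread portion of that wire, in order.

**Middle part.** For each pool, take one slot per cell, in lexicographic order. The slot of a selected cell contains only its markers. The slot of any other cell does the following.

1. Visit the cell's mirror jumpers, in reverse gate order.
2. Read the cell wire that holds this cell.
3. Walk backwards through the unread portion of its twin.
4. Visit the cell's original jumpers, in gate order.

The two steps between a jumper and a wire are links. Every vertex has now been visited exactly once.

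**Prices.** Every link has an *owner*, which depends only on the pair of vertices.

- Links in switches and root gates belong to the node concerned.
- In (d), the special links of slot $u$ belong to $u$.
- Every other link in (b)–(d) touches a carrier supplied by a parent, and belongs to that parent.
- Middle links belong to the leaf whose wire they touch.

The same rules apply in the mirror copy. A link whose owner has depth $i$ costs $2^{-i}$.

In any walk each node owns $O(r^2)$ links. Each node accounts for $O(r^2)$ wires of size $O(R)$ and $O(r)$ wires of size $O(CR)$. Clocks, markers and jumpers add $O(r^3R)$ vertices. Hence
$$\mathrm{OPT}=O(r^3),\qquad n=O(r^2R^2).\tag{3}$$

### 3.4 What a comparison reveals

**Lemma 7.** Each free pair has the same orientation for all secrets. For each link $e$ with owner $x$, the following hold.

1. Its orientation is determined by $\kappa_x$, $p_x$ and the targets of $x$.
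2. It has a fixed default orientation outside an event $H_e$. This event prescribes at least $r-1$ bits of $\kappa_xp_x$, or of $p_xz$ for one fixed target $z$ of $x$.

*Proof.* Reversing the order exchanges the two copies, so it suffices to treat the original copy and the middle part.

Consider the vertices of a carrier's wires that correspond to slot $\tau$, including the inserted ones.

- **Input vertices** are visited before slot $\tau$ unless the carrier has slot $\tau$. If its slot is smaller, they have already been read. If it is larger, they were written before the gate.
- **Output vertices** are visited after slot $\tau$ unless the carrier has slot $\tau$. If its slot is smaller, they are left unwritten in this gate. If it is larger, they are written later.

*Free pairs.* Steps along wires, between markers, and common to all secrets have fixed orientation. By the first observation, every $g_\tau^-$ precedes the second clock of slot $\tau$. Likewise, every $g_{\tau,j}^-$ precedes its jumper if the cell is selected. Otherwise the jumper is in the middle part and is later still. The same holds in root gates, whose wires are all read in the first part.

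The original jumpers of a cell always occur in gate order. They lie in their middle slot or earlier, so they precede its end marker. The mirror jumpers are symmetric. This covers all free pairs.

*Links.* Suppose $p\to q$ is a link in slot $\tau$ for some secret. For every secret, $p$ is visited no earlier than that slot and $q$ no later. So $p\prec q$ requires both to be visited in the slot. In particular, each carrier involved must have slot $\tau$.

Suppose this holds and both endpoints lie on wires. The actual walk then links the same two wires. Let $\phi$ be the actual offset and $\psi$ the offset of $p\to q$.

- If $\psi<\phi$, both vertices precede the actual link. The walk from $p$ to that link stays on the wire of $p$, so $q\prec p$.
- If $\psi>\phi$, both follow the actual link. The walk from that link to $q$ stays on the wire of $q$, so again $q\prec p$.
- If $\psi=\phi$, then $p\prec q$ exactly when $p$ lies in the written portion of its wire.

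For a link leaving a jumper in a birth or root gate, $p\prec q$ exactly when the cell is selected and the carrier, if any, has slot $\tau$. For a middle link, $p\prec q$ exactly when the cell wire holds that cell.

Thus $p\prec q$ prescribes one of the following:

- in a switch, the owner's key or $r-1$ consecutive bits of $\kappa_xp_xz$;
- in a root gate or a special link of (d), the owner's key;
- in every other case, a whole target of the owner.

A window of $r-1$ bits cannot meet both $\kappa_x$ and $z$. This proves part 2.

All the conditions above can be evaluated from the owner's key, pad and targets. In particular, since the maps $\tau_s$ are injective, a rider shares a slot with a parent's carrier exactly when it has the corresponding child's address. This proves part 1. ∎

## 4. Analysis of the hard instance

We replace comparisons by a more informative game, and show that the root's key remains hidden in that game.

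### 4.1 Atoms and patterns

Regard each bijection as a matching between two sets of *points*. Regard each pool as a matching of its cells with its blocks and leaves, where a block is matched to its selected cell. Different matchings use disjoint points. Each pad is one further point.

An *atom* says that two given points are matched, or that a pad has a given value. At depth $i$, write $h=2^i$ and $M=R/h$. Every atom has a weight, and every true atom belongs to a node.

| Atom | Weight | Belongs to |
|---|---|---|
| $u$ is child $b$ of $x$ | $4/h$ | $x$ |
| $a_u=a$ | $4/h$ | $u$ |
| $j_u=j$ | $C/M$ | $u$ |
| $\phi_a=\phi$ | $C/M$ | the parent of the node with address $a$ |
| a leaf is matched to a given cell | $4/R$ | that leaf |
| $p_x=p$ | $1/R$ | $x$ |

The *holder* of a point is the node to which its true atom belongs.

*Opening* a node reveals all true atoms belonging to it and to its descendants. These nodes become *open*, and the points of the revealed atoms become *exposed*. Opening a node of depth $i$ has *mass* $2^{-i}$. The game ends if the total mass exceeds $1/32$. Until then, at most a $1/32$ fraction of each depth is open.

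A *pattern* is a conjunction of atoms with disjoint points. Its weight, $\operatorname{wt}$, is the product of their weights. It is *live* if none of its points is exposed.

**Lemma 8.** For each link $e$, one can maintain a growing list of patterns, each with at most seven points, of total weight at most $\gamma/R$, where $\gamma=48C^2$. While the owner is not open, $H_e$ is equivalent to the union of the live patterns, given the revealed atoms. Once the owner is open, no pattern is live and the orientation of $e$ is known.

*Proof.* Let $x$ be the owner, and let $H_e$ prescribe $t\ge r-1$ bits. Every pattern will specify $p_x$.

If $H_e$ concerns the key, list all consistent choices of $(j_x,a_x,p_x)$. Their total weight is $4C2^{-t}$. If it concerns a cell of a leaf, list all consistent choices of cell and pad. Their total weight is $4\cdot2^{-t}$.

Otherwise $H_e$ concerns a target $z$ in (2), for child $b$. List all consistent patterns
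$$\{u\text{ is child }b\text{ of }x,\quad a_u=a,\quad\phi_a=\phi,\quad p_x=p\}.$$
The bits of $z$ come from distinct positions of $(u,a,\phi)$. So the total weight is $16C2^{-t}$.

For each $u$ that is or becomes open, also list the consistent patterns with $a$ equal to its revealed address, omitting the address atom. With true addresses, the map $(u,\phi,p)\mapsto pz$ is injective. Since $|z|\le r+m+1$, at most $2CR^22^{-t}$ such patterns are ever added. Each has weight $4C/R^2$.

The total is at most $(32C+16C^2)/R\le\gamma/R$. While $x$ is not open, the only true atom of these patterns that can be revealed is a child's address, and we have accounted for it. The last assertion follows from Lemma 7. ∎

### 4.2 The game

Fix a deterministic algorithm that spends at most $\Lambda$. By Lemma 7, we need only handle comparisons of links whose owner is not open.

For such a link $e$, we *probe* $H_e$. If it holds, we open the owner, which determines the answer. If it fails, we give the default answer and declare its list of patterns *forbidden*.

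The *load* of a point is the total weight of all patterns ever forbidden by probes that contain it. For a cell, we count only patterns that match it to a leaf. A block of size $M$ is *depleted* if fewer than $M/C$ of its cells remain after removing those matched to open leaves.

Put $\theta=1/100$. After each probe, repeatedly apply the first applicable rule.

1. If an unexposed block is depleted, open its holder.
2. If an unexposed point other than a cell has load above $\theta$, open its holder.
3. If an unexposed cell has load above $\theta$, open its holder.

We also express the injectivity of the maps $\tau_s$ by forbidden patterns. These are the pairs of address atoms that cause a collision. When one atom of such a pair is revealed, the other becomes a forbidden pattern on its own.

Given the history, the secret is uniform among all choices that contain the revealed atoms and avoid the live forbidden patterns. Indeed, every such choice produces the same history.

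**Lemma 9.** Immediately before any probe or application of rule 3, every live pattern $H$ with at most seven points has conditional probability at most $2\operatorname{wt}(H)$. Also, the address bijections required in §3.1 exist.

*Proof.* We first show that the live forbidden patterns at any point have total weight at most $3\theta$.

Collisions in $\tau_s$ are possible only if $s>m$. For such $s$, a given address atom collides with at most $2^{i-s}2^{s-m}=h/C$ others. Collision pairs therefore contribute at most $16r/C$ at a point. The revealed addresses form a matching, so for each $s$ they forbid at most $h/C$ single atoms at a point. These contribute at most $4r/C$. Together this is at most $\theta$.

Probes contribute at most $\theta$ at a point other than a cell. The load of a cell increases only at probes, so it is at most $\theta+\gamma/R\le2\theta$. Live patterns matching that cell to its block add at most $\theta$, since they also load the block. This proves the bound $3\theta$.

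Now sample uniformly subject only to the revealed atoms. Suppose no pattern in a family $\mathcal S$ shares a point with $H$. We claim that
$$\Pr[H\mid\text{no pattern of }\mathcal S\text{ holds}]\le\operatorname{wt}(H).\tag{4}$$
Bound the atoms of $H$ successively, each conditioned on the earlier ones. Any outcome containing the current atom can be modified as follows, counting the identity as one modification.

- In a bijection, swap partners with any unexposed point on the same side that is not used by an earlier atom. The patterns we use have at most two atoms in one bijection, and for them there are at least $h/4$ choices. The same bound holds for any pattern with at most seven points, since it has at most three such atoms.
- For a leaf atom, swap cells with any unexposed leaf of that pool not used by an earlier atom. There are at least $R/4$ choices.
- For a block atom, swap the partners of its cell and any unexposed cell of that block. There are at least $M/C$ choices. We treat block atoms before leaf atoms.
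- For a pad, choose any of its $R$ values.

In each case the result determines both the original outcome and the choice. Every newly true atom touches a point of $H$, so no pattern of $\mathcal S$ is created. This proves (4).

Finally, we show by induction on $|\mathcal S|$ that $\Pr[H\mid\text{avoid }\mathcal S]\le2\operatorname{wt}(H)$ for every family $\mathcal S$ of live forbidden patterns. Let $\mathcal S_1$ be those sharing a point with $H$, and let $\mathcal S_2$ be the rest. By induction,
$$\Pr[\text{avoid }\mathcal S_1\mid\text{avoid }\mathcal S_2]\ge1-2\cdot7\cdot3\theta>\tfrac12.$$
Dividing (4), applied to $\mathcal S_2$, by this bound completes the step.

Every live forbidden pattern has weight below $1/2$, so the same induction shows that all conditioning events have positive probability. Applied before any probe, this proves that the required address bijections exist. ∎

### 4.3 Few blocks are depleted

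**Lemma 10.** With probability $1-o(1)$ over the secret, the following holds for every set $X$ of nodes with total mass at most $1/32$. In a pool with block size $M$, opening $X$ depletes at most $8r|X|/M$ blocks, and none if $M\le C$.

*Proof.* The selected cell is never matched to a leaf, which handles $M\le C$. Let $M>C$. Fix the tree, a set $X$ of size $k\ge1$, and $t=\lceil8rk/M\rceil$ blocks.

If all these blocks are depleted, at least $tM/2$ of their cells are matched to leaves below $X$. There are at most $R/32$ such leaves, and the pool uses at least $R/2$ leaves. The pool is independent of the tree, so the probability is at most
$$2^{tM}16^{-tM/2}=2^{-tM}.$$

There are at most $R^t\le2^{tM/2}$ choices of blocks and $(2R)^k$ choices of $X$. The union bound gives $(2R)^kR^{-4k}$. Summing over $k$ and the $2r+1$ pools gives $o(1)$. ∎

### 4.4 Proof of Theorem 2

Let $\mu$ be the total mass of the openings not caused by rule 1. We bound its three contributions.

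*Successful probes.* A probe succeeds with conditional probability at most $2\gamma/R$. The resulting mass equals the price of the link. The expected contribution is at most $2\gamma\Lambda/R$.

*Rule 2.* A probe of price $c$ creates total load at most $7\gamma/R$. Apart from cells, the points it loads have holders at least as deep as its owner. Opening such a holder has mass at most $c$. Each point triggers the rule at most once, so the contribution is at most $7\gamma\Lambda/(\theta R)$.

*Rule 3.* Only probes of price $1/R$ load cells. There are at most $\Lambda R$ of these, so the rule applies at most $\gamma\Lambda/\theta$ times. By Lemma 9, the cell is selected with conditional probability at most $2C/M$. In that case the opening has mass at most $2/h$. Otherwise it has mass $1/R$. Each application therefore has expected mass at most $(4C+1)/R$.

Altogether,
$$\mathbb E\mu=O(r^3\Lambda/R).\tag{5}$$

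Suppose the conclusion of Lemma 10 holds and the total mass exceeds $1/32$. Let $X$ be the set of nodes at which openings were made, excluding the last opening. Every block that triggered rule 1 is depleted by $X$.

Summing Lemma 10 over the pools, rule 1 applied at most $16r|X|/C\le|X|/2$ times. There were at most $R\mu$ other openings, so $|X|\le2R\mu$. Within one pool, rule 1 contributed mass at most
$$\frac{8r|X|}{M}\cdot\frac2h\le32r\mu.$$
The total mass is therefore $O(r^2)\mu$.

Take $\Lambda=\varepsilon R/r^5$ for a sufficiently small constant $\varepsilon>0$. By (5), Lemma 10 and Markov's inequality, the total mass exceeds $1/32$ with probability at most $1/4$.

The correct order determines the root's key. So after outputting the correct order, an algorithm can open the root with one more comparison, of price 1. Hence a deterministic algorithm spending at most $\Lambda-1$ is correct with probability at most $1/4$ over the secret.

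Fixing its random choices and truncating it, we conclude that any algorithm with error at most $1/3$ has expected cost $\Omega(R/r^5)$ on some secret. By (3), its ratio is $\Omega(R/r^8)$.

For a given $n$, choose $R=\Theta(\sqrt n/\log n)$ so that the instance fits, and append a free path of the remaining vertices. The ratio is $\Omega(\sqrt n/\log^9n)$. ∎

## 5. Remarks

The lower bound does not depend on zero or infinite prices. Replacing $0$ by $1/n$ adds at most 1 to OPT. Replacing $\infty$ by $n$ leaves those comparisons beyond the budget $\Lambda$.

Theorem 2 also applies to deterministic algorithms, but Theorem 1 uses randomness. The optimal deterministic ratio, the exact logarithmic factor, and the optimal ratio for a fixed number of distinct prices are not determined here.

## References

1. M. Charikar, R. Fagin, V. Guruswami, J. Kleinberg, P. Raghavan, A. Sahai. Query strategies for priced information. *JCSS* 64(4):785–819, 2002.
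2. Z. Huang, S. Kannan, S. Khanna. Algorithms for the generalized sorting problem. FOCS 2011.
3. P. Lu, X. Ren, E. Sun, Y. Zhang. Generalized sorting with predictions. SOSA 2021; arXiv:2011.00172.
4. W. Kuszmaul, S. Narayanan. Stochastic and worst-case generalized sorting revisited. FOCS 2021; arXiv:2111.07222.
5. S. Behnezhad, S. Ferrante. Generalized sorting via four-cycles. arXiv:2611.06745.
6. Khanna, Putterman, Song, 2026. An $O(n\log^4n)$ bound for generalized sorting, as cited in [8].
7. Mumey, 2026. A polynomial-time $O(n\log^4n)$ bound for generalized sorting, as cited in [8].
8. M. Daliri, L. Mackey. Optimal generalized sorting. arXiv:2612.06291.
9. A. Gupta, A. Kumar. Sorting and selection with structured costs. FOCS 2001.
10. M. Goswami, R. Jacob. An algorithm for bichromatic sorting with polylog competitive ratio. arXiv:2311.05773.
11. M. Goswami, R. Jacob. arXiv:2211.04601.
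12. S. H.-C. Jiang, W. Wang, Y. Zhang, Y. Zhang. Algorithms for the generalized poset sorting problem. ICALP 2024; arXiv:2304.01623.
13. P. Erdős, J. Spencer. Lopsided Lovász local lemma and Latin transversals. *Discrete Applied Mathematics* 30:151–154, 1991.
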